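\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\p{\partial}
\def\bu{\mathbf{u}}
\def\cB{\mathcal{B}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cD{\mathcal{D}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[3D anisotropic Klein--Gordon systems]{Global solutions of 3D anisotropic Klein--Gordon systems with arbitrary light cones and masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the propagation of massive waves in anisotropic media, we study quadratic quasilinear Klein--Gordon systems in $3D$ in which each component has its own mass and its own ellipsoidal light cone. Such systems have in general no common rotations, boosts or scaling, and their space-time resonances can be degenerate along unbounded sets.

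We prove global existence and scattering for every such system, without any nonresonance, nondegeneracy or null condition. The smallness threshold is locally uniform in the cones and the masses. The data need only be small in a high Sobolev norm and in $L^2$ with the weight $\langle x\rangle^{\beta}$, $\beta>1/2$. The exponent $1/2$ is sharp: for $\beta<1/2$, we exhibit a system for which arbitrarily small data lead to blow-up.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and the class of systems}

In an anisotropic medium, each mode travels with speeds that depend on the direction, and in general no change of coordinates makes all the modes isotropic. For massless waves, X.~Wang \cite{Wang} treated a model of uniaxial crystal optics in which two light cones touch along an axis. We consider the massive counterpart of this problem, in which the speed depends on the frequency as well, and we allow all relative positions of the cones.

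Let $u=(u_1,\dots,u_n):[0,\infty)\times\R^3\to\R^n$ and $\bu:=(u,\p_tu,\nabla u)$. With $\p_0=\p_t$, the system is
\be\label{system}
\left\{\begin{array}{l}
\displaystyle L_au_a=\sum_{b=1}^n\sum_{\mu,\nu=0}^3G_{ab}^{\mu\nu}(\bu)\p_\mu\p_\nu u_b+F_a(\bu),\qquad a=1,\dots,n,\\[4mm]
L_a:=\p_t^2+2(w_a\cdot\nabla)\p_t-\nabla\cdot A_a\nabla+m_a^2 .
\end{array}\right.
\ee
The masses $m_a$, the vectors $w_a\in\R^3$ and the real symmetric matrices $A_a$ are constant. We ask only that, for some $K\geq1$,
\be\label{param}
K^{-1}\leq m_a\leq K,\qquad K^{-1}I\leq A_a\leq KI,\qquad |w_a|\leq K .
\ee
The cones may therefore be nested, tangent or crossing. The functions $G$ and $F$ are smooth and real valued, and
\be\label{sym}
G(0)=0,\qquad F(0)=0,\qquad dF(0)=0,\qquad G^{\mu\nu}_{ab}=G^{\nu\mu}_{ab}=G^{\mu\nu}_{ba}.
\ee
The last condition is the usual one that makes the system symmetric hyperbolic.

Two components in the geometry of \cite{Wang} already show the difficulty. Take the dispersion relations $\Lambda_1=\sqrt{1+|\xi|^2}$ and $\Lambda_2=\sqrt{4+\xi_1^2+2\xi_2^2+2\xi_3^2}$. The phase $\Lambda_1(\xi)-\Lambda_2(\xi-\eta)+\Lambda_1(\eta)$ and its $\eta$-gradient vanish on the whole line $\xi=-\eta\in\R(1,0,0)$, and its $\eta$-Hessian has rank one there. We ask whether such resonances can ever destroy small solutions, and how much spatial decay of the data is needed to exclude this.

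\subsection{Previous results}

For one equation in $3D$, small data global existence is due to Klainerman \cite{Kl} and Shatah \cite{Sh}. Systems with a common cone and different masses were studied by Hayashi--Naumkin--Wibowo \cite{HNW}.

Distinct speeds produce large sets of space-time resonances, in the sense of \cite{GMS,GNT}. The results on this problem concern the isotropic operators $\p_t^2-c_a^2\Delta+m_a^2$. Germain \cite{Ge} treated semilinear systems under a separation condition on the resonances. Ionescu--Pausader \cite{IP} treated quasilinear systems under conditions on $(c_a,m_a)$ that make the resonances nondegenerate, and asked whether those conditions can be removed. Deng \cite{De} removed them. His theorem is the closest predecessor of ours. Its proof exploits spherical symmetry through the rotation vector fields, which do not commute with the operators in \eqref{system}. For isotropic multispeed systems in $2D$, see Zhu \cite{Zhu}.

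The norms in \cite{IP} are modelled on $L^2$ with a weight of order slightly above one. For a single equation no weight is needed, see Hou--Yin \cite{HY}. The same holds for semilinear systems with a common cone if $2\min m_a>\max m_a$, see Schottdorf \cite{Sch}. We are not aware of an earlier determination of the weight needed for general systems, even isotropic ones.

On the anisotropic side, the literature deals with massless systems. Anderson \cite{An} studied cubic systems in $2D$, and Klainerman--Wang \cite{KW} studied cubic systems in $3D$. Wang \cite{Wang} handled a quadratic system in $3D$ with a null structure, and our strategy comes from that paper. It replaces vector fields by a fractionally weighted atomic norm paired with an $L^\infty_\xi$ bound. Interactions are sorted by the differences of the group velocities, and the worst ones are controlled because their frequencies lie in a thin set.

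\subsection{The main results}

\begin{theorem}\label{main}
For every $\beta>1/2$ there is an integer $N=N(\beta)$ with the following property. Assume \eqref{param} and \eqref{sym}. There is $\epsilon_0>0$ such that, if
\be\label{data}
\|\bu(0)\|_{H^N}+\|\langle x\rangle^\beta\bu(0)\|_{L^2}\leq\epsilon\leq\epsilon_0,
\ee
then \eqref{system} has a unique global solution with $\bu\in C([0,\infty);H^N)$, and
\be\label{final}
\sup_{t\geq0}\|\bu(t)\|_{H^N}+\int_0^\infty\|\bu(t)\|_{W^{1,\infty}}\,dt\lesssim\epsilon .
\ee
Moreover, there is a solution $u^\infty$ of the linear system $L_au_a^\infty=0$ such that
\be\label{scatter}
\|\bu(t)-\bu^\infty(t)\|_{L^2}\lesssim\epsilon^2\langle t\rangle^{-1/4}.
\ee
The number $\epsilon_0$ and the implicit constants depend only on $\beta,K,n,G,F$.
\end{theorem}

\begin{theorem}\label{sharp}
Let $0\leq\beta<1/2$, $N\geq0$ and $\epsilon>0$. There are Schwartz data, with the sum of the norms in \eqref{data} at most $\epsilon$, for which the system
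\be\label{example}
(\p_t^2-\Delta+4)u_1=0,\qquad(\p_t^2-\Delta+1)u_2=u_1u_2,\qquad(\p_t^2-\Delta+1)u_3=u_2^2+u_3^2
\ee
has no $C^2$ solution on $[0,\infty)\times\R^3$.
\end{theorem}

\begin{remark}
The linear part enters $\epsilon_0$ only through $K$. Thus the threshold does not deteriorate when cones merge or when the parameters approach a degenerate configuration.
\end{remark}

\begin{remark}
By interpolation, the convergence in \eqref{scatter} also holds in $H^s$ for $s<N$, at a smaller rate. We do not decide the endpoint $\beta=1/2$, and we make no attempt to minimize $N$.
\end{remark}

\subsection{Ideas of the proof and the plan of the paper}

We work at times $t\sim T$ and split the profile of the solution into pieces located at $|x|\sim R$.

\smallskip
$\bullet$\quad\textit{Step (i)}\quad Decay in an integrated sense.

The energy estimate only requires a bound in $L^1_tW^{1,\infty}_x$. A piece $\phi$ of the profile contributes $R^{1/2}\|\phi\|_{L^2}$ to this norm, so the relevant weight has order $1/2$. This is also the scaling-critical weight for the quadratic Schr\"odinger equation, see \cite{NO}.

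\smallskip
$\bullet$\quad\textit{Step (ii)}\quad Differences of group velocities.

If free waves issued from $|x|\sim R$ and from $|x|\sim R'\gg R$ meet at time $T$, their velocities differ by about $R'/T$. This yields the bilinear estimate \eqref{bilinear}, which holds for any two cones. For Schr\"odinger waves it is the pseudo-conformal image of Bourgain's estimate \cite{Bo2}; these two tools are used together in \cite{SW}. The estimate controls the weight $1/2$ with no power of $T$ gained or lost. When both inputs have $R\geq T^\kappa$, logarithmic decay in $R$ is then enough to sum over $T$.

\smallskip
$\bullet$\quad\textit{Step (iii)}\quad Thinness of the resonant set.

For well localized inputs we need a power gain. We show that resonant velocities are zeros of an explicit polynomial of degree at most eight. If it is nonzero, the nearly resonant frequencies form a thin set. If it is zero, the three cones coincide and the output travels with the inputs. No Hessian of the phase appears in this argument.

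\smallskip
$\bullet$\quad\textit{Step (iv)}\quad The loss of derivatives and the $L^\infty_\xi$ norm.

A logarithmic gain cannot pay for the derivatives lost in High $\times$ Low interactions. However, whenever such an interaction has no power gain, its output obeys a good $L^\infty_\xi$ bound. A high frequency input with this bound does produce a power gain, so the loss occurs only once. We encode this in a $Z$-norm that is a sum of two norms, a device taken from \cite{IP}.

\smallskip
Section \ref{secboot} sets up the bootstrap argument, proves the estimates for free waves, and derives Theorem \ref{main} from three propositions. Two of them are proved in section \ref{secenergy}, and the $Z$-norm estimate in section \ref{secZ}. Section \ref{secsharp} proves Theorem \ref{sharp}.

\section{The bootstrap argument}\label{secboot}

\subsection{Notation}

The letters $T\geq2$, $R\geq1$ and $\lambda\geq1$ denote powers of two, and $D=-i\nabla$. Implicit constants may depend on $\beta,K,n,G,F$. In a factor $\lambda^C$, the exponent $C$ is always an absolute constant.

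Fix a smooth radial function $0\leq\psi\leq1$ with $\psi=1$ for $|x|\leq1$ and $\psi=0$ for $|x|\geq2$. Let $\varphi_1=\psi$, let $\varphi_R(x)=\psi(x/R)-\psi(2x/R)$ for $R\geq2$, and let $P_\lambda=\varphi_\lambda(D)$. Put $\cD_1=\{|x|\leq4\}$ and $\cD_R=\{R/4\leq|x|\leq4R\}$ for $R\geq2$. At time $T$ we merge all scales above $T$ by setting
\[
\varphi_R^T=\varphi_R,\quad\cD_R^T=\cD_R\quad(R<T),\qquad\qquad\varphi_T^T=1-\psi(2x/T),\quad\cD_T^T=\{|x|\geq T/4\}.
\]
Then $\sum_{R\leq T}\varphi_R^T=1$. We write $\tilde\varphi_R$ and $\tilde\varphi^T_R$ for similar cutoffs that equal one on the supports of $\varphi_R$ and $\varphi_R^T$ and are supported in $\cD_R$ and $\cD_R^T$. Multiplication by any of these cutoffs is uniformly bounded for both norms $\|g\|_{L^2}$ and $\|\widehat g\|_{L^\infty}$.

For $0<\rho\leq1$, a \emph{$\rho$-cube} is a cube $B$ of side $2\rho$ centered at a point of $\rho\Z^3$. We fix a partition of unity $\{\theta_B\}$ with $\operatorname{supp}\theta_B\subset B$ and $|\p^\gamma\theta_B|\lesssim_\gamma\rho^{-|\gamma|}$.

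The dispersion relations are
\[
\Lambda_{a,\pm}(\xi)=w_a\cdot\xi\pm\Omega_a(\xi),\qquad\Omega_a(\xi)=\sqrt{m_a^2+A_a\xi\cdot\xi+(w_a\cdot\xi)^2}.
\]
From now on $\Lambda,\Lambda',\Lambda_1,\Lambda_2,\Lambda_3$ denote arbitrary members of this family. They satisfy
\be\label{convex}
|\p^\gamma\Lambda(\xi)|\lesssim_\gamma\langle\xi\rangle^{1-|\gamma|},\qquad\pm\nabla^2\Lambda_{a,\pm}(\xi)\gtrsim\langle\xi\rangle^{-3}I .
\ee
In particular, on a ball $|\xi|\lesssim\lambda$,
\be\label{inj}
|\nabla\Lambda(\xi)-\nabla\Lambda(\eta)|\gtrsim\lambda^{-3}|\xi-\eta|,\qquad|\det\nabla^2\Lambda|\gtrsim\lambda^{-9}.
\ee

Given $T$ and $R\leq T$, a \emph{wave of type $(R,\lambda)$} is a function
\[
V(t)=e^{-it\Lambda(D)}p(D)\phi ,
\]
where the \emph{datum} $\phi\in L^2$ is supported in $\cD_R^T$, and $p$ is supported in $\cD_\lambda$ with $|\p^\gamma p|\lesssim_\gamma1$. Unless another interval is shown, $L^qL^r$ means $L^q_t(J;L^r_x)$ with $J=[T/2,4T]$.

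\subsection{The bootstrap assumption}

Since $L_a=(\p_t+i\Lambda_{a,+})(\p_t+i\Lambda_{a,-})$, we define the half-waves and the profiles by
\[
U_{a,\pm}=(\p_t+i\Lambda_{a,\mp})u_a,\qquad f_{a,\pm}=e^{it\Lambda_{a,\pm}}U_{a,\pm}.
\]
We have $U_{a,-}-U_{a,+}=2i\Omega_au_a$. Hence the vectors $U$ and $\bu$ are obtained from each other by matrices of smooth Fourier multipliers of order zero. For small $\bu$ we can solve \eqref{system} for $\p_t^2u$. The right hand side then becomes a smooth function $\cN_a(\bu,\nabla\bu)$ vanishing to second order at the origin, and
\[
\p_tf_{a,\pm}=e^{it\Lambda_{a,\pm}}\cN_a .
\]

We may assume $\beta\leq1$. The estimates of subsection \ref{secfree} and Lemmas \ref{rough}--\ref{highlow} concern free waves only. Let $C_*\geq10$ be an absolute integer that exceeds every exponent $C$ in them, and let $\kappa\in(0,10^{-3}]$ be the absolute constant of Lemma \ref{thin}. We set
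\[
N_1=C_*+2,\quad N_2=6N_1+2,\quad N_3=N_1+N_2,\quad\delta=\frac{\kappa}{10N_3},\quad\alpha=\frac{2\beta-1}{4},\quad N=\Big\lceil\frac{10N_3}{\alpha\delta}\Big\rceil .
\]
Our $Z$-norm is defined by
\be\label{Znorm}
\begin{split}
|g|_{R,\lambda}&:=\inf_{g=g'+g''}\Big\{\lambda^{N_1}R^{1/2}\|g'\|_{L^2}+R^{1/2}\|g''\|_{L^2}+R^{-3/4}\|\widehat{g''}\|_{L^\infty}\Big\},\\
\|g\|_{Z_T}&:=\sup_{\lambda}\sup_{R\leq T}\lambda^{N_2}|\varphi_R^TP_\lambda g|_{R,\lambda}.
\end{split}
\ee
The choice $g''=0$ gives
\be\label{trivialZ}
|g|_{R,\lambda}\leq\lambda^{N_1}R^{1/2}\|g\|_{L^2},\qquad\|g\|_{Z_T}\lesssim T^{1/2}\|g\|_{H^{N_3}}.
\ee

For a solution on $[0,T_*]$ satisfying \eqref{data}, let
\[
I_T=[T,2T]\cap[0,T_*],\qquad\cJ_T(\tau)=\int_{I_T}e^{i\tau t}\p_tf(t)\,dt .
\]
The bootstrap assumption consists of the two bounds
\begin{gather}
\sup_{0\leq t\leq T_*}\|\bu(t)\|_{H^N}+\int_0^{T_*}\|\bu(t)\|_{W^{1,\infty}}\,dt\leq\epsilon^{1/2},\label{boot1}\\
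\sup_T\Big[T^{3/4}\|\p_tf\|_{L^2(I_T;L^2)}+(\log T)^{10}\sup_{|\tau|\leq T^{-1/4}}\|\cJ_T(\tau)\|_{Z_T}\Big]\leq\epsilon .\label{boot2}
\end{gather}

\subsection{Linear and bilinear estimates for localized waves}\label{secfree}

If $\widehat g$ is supported in $|\xi|\lesssim\lambda$, then
\be\label{disp}
\|e^{-it\Lambda}g\|_{L^\infty}\lesssim\lambda^C\langle t\rangle^{-3/2}\|g\|_{L^1}.
\ee
After a linear change of coordinates, this is the classical dispersive estimate for the Klein--Gordon equation, see \cite[Chapter 7]{Ho}. Interpolation gives the rate $\langle t\rangle^{-3/4}$ from $L^{4/3}$ to $L^4$. The $TT^*$ argument and Young's inequality in $t$ then give
\be\label{str}
\|e^{-it\Lambda}g\|_{L^2L^\infty}+T^{-1/8}\|e^{-it\Lambda}g\|_{L^2L^4}\lesssim\lambda^C\|g\|_{L^2}.
\ee
Suppose in addition that $\widehat g$ is supported in a $\rho$-cube. For a bump function $\theta$ adapted to this cube, the kernel of $e^{-it\Lambda}\theta(D)^2$ is $O(\lambda^C\min\{\rho^3,|t|^{-3/2}\})$. The time integral of this bound is $O(\lambda^C\rho)$, so the same argument yields
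\be\label{strcube}
\|e^{-it\Lambda}g\|_{L^2L^\infty}\lesssim\lambda^C\rho^{1/2}\|g\|_{L^2}.
\ee

\begin{lemma}\label{free}
Let $V=e^{-it\Lambda}p(D)\phi$ and $V'=e^{-it\Lambda'}p'(D)\phi'$ be waves of types $(R,\lambda)$ and $(R',\lambda')$. Then
\begin{align}
\|V\|_{L^2L^\infty}&\lesssim\lambda^C(R/T)^{1/2}\min\{1,RT^{-1/2}\}\|\phi\|_{L^2},\label{linear}\\
\|VV'\|_{L^2L^2}&\lesssim\lambda^CR\,(TR')^{-1/2}\|\phi\|_{L^2}\|\phi'\|_{L^2}.\label{bilinear}
\end{align}
\end{lemma}

\begin{proof}
If $R=T$, both bounds follow from \eqref{str} and H\"older's inequality. Let $R<T$ and $\rho=\max\{R/T,1/R\}$, so that $\rho^{-1}\leq R\leq T\rho$.

\smallskip
$\bullet$\quad\textit{Decomposition into tubes.}
For each $\rho$-cube $B$ that meets $\cD_\lambda$, let $v_B$ be the value of $\nabla\Lambda$ at its center, and put
\[
V_B=\theta_B(D)V,\qquad\omega_B=\Big\langle\frac{x-tv_B}{T\rho}\Big\rangle,\qquad c_B=\sum_{|\gamma|\leq6}R^{-|\gamma|}\|\p^\gamma\widehat\phi\|_{L^2(B)}.
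\]
The support of $\phi$ gives $\sum_Bc_B^2\lesssim\|\phi\|_{L^2}^2$. By \eqref{inj}, $\sum_B\omega_B^{-4}\lesssim\lambda^9$ for $t\in J$. Therefore
\be\label{square}
|V|^2\lesssim\lambda^9\sum_B|\omega_B^2V_B|^2 .
\ee
For any symbol $q$ and any $v\in\R^3$,
\be\label{comm}
(x-tv)e^{-it\Lambda}q(D)\phi=e^{-it\Lambda}\Big[q(D)(x\phi)+\big(i\nabla q+t(\nabla\Lambda-v)q\big)(D)\phi\Big].
\ee
We apply this up to four times with $v=v_B$, using $|\nabla\Lambda-v_B|\lesssim\rho$ on $B$ and $\rho^{-1}\leq R\leq T\rho$. For $t\in J$ we obtain
\be\label{majorant}
\omega_B^4|V_B|\lesssim\sum_g|e^{-it\Lambda}g| .
\ee
The sum runs over boundedly many time-independent functions $g=q(D)((x/R)^\gamma\phi)$. Here $|\gamma|\leq4$, and $q$ is supported in $B$ and obeys the same bounds as $\theta_B$. As $\rho^{-1}\leq R$,
\[
\|g\|_{L^2}+R^{-3/2}\|g\|_{L^1}\lesssim\|\langle x/R\rangle^2g\|_{L^2}\lesssim c_B .
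\]
We use \eqref{strcube} if $R\geq T^{1/2}$ and \eqref{disp} if $R<T^{1/2}$. In both cases,
\be\label{tubelinear}
\|\omega_B^4V_B\|_{L^2L^\infty}\lesssim\lambda^C(R/T)\rho^{-1/2}c_B .
\ee
Together with \eqref{square}, this proves \eqref{linear}.

\smallskip
$\bullet$\quad\textit{The gain from a difference of velocities.}
We claim that, for every $h\in L^2$,
\be\label{claim}
\|\omega_B^3V_B\,e^{-it\Lambda'}h\|_{L^2L^2}\lesssim\lambda^C(R/T)\,c_B\,\big\|(\rho+|\nabla\Lambda'-v_B|)^{-1/2}\widehat h\big\|_{L^2}.
\ee
Let $C'$ be a large constant. The part of $\widehat h$ where $|\nabla\Lambda'-v_B|\leq2C'\rho$ is covered by \eqref{tubelinear}. We split the rest into three parts according to the largest component of $\nabla\Lambda'-v_B$. By symmetry, we may assume that on the support of $\widehat h$,
\[
d(\zeta):=|\p_1\Lambda'(\zeta)-v_{B,1}|\geq\tfrac12|\nabla\Lambda'(\zeta)-v_B|\geq C'\rho .
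\]

Suppose that $R\geq T^{1/2}$. For fixed $\eta_2,\eta_3$, consider the map
\[
(\eta_1,\zeta)\longmapsto\big(\eta+\zeta,\ \Lambda(\eta)+\Lambda'(\zeta)\big),\qquad\eta\in B,\quad\zeta\in\operatorname{supp}\widehat h .
\]
Its Jacobian is $|\p_1\Lambda(\eta)-\p_1\Lambda'(\zeta)|\sim d(\zeta)$. The map is injective. Indeed, when $\eta+\zeta$ is fixed, $\eta_1$ ranges over an interval of length $2\rho$. On that interval $\p_1\Lambda(\eta)-\p_1\Lambda'(\zeta)$ varies by $O(\rho)$, so it keeps its sign if $C'$ is large. We apply Plancherel's theorem in $(t,x)$, and then the Minkowski and Cauchy--Schwarz inequalities in $(\eta_2,\eta_3)$. This gives
\[
\|e^{-it\Lambda}g\cdot e^{-it\Lambda'}h\|_{L^2(\R^4)}\lesssim\rho\|g\|_{L^2}\|d^{-1/2}\widehat h\|_{L^2}.
\]
Since $\rho=R/T$, \eqref{claim} follows from \eqref{majorant}.

Suppose that $R<T^{1/2}$. By \eqref{convex}, the function $\zeta_1\mapsto\Lambda'(\zeta)-v_B\cdot\zeta$ has at most two monotone branches. We use it as a new variable on each branch, as in \cite{KPV}. Plancherel's theorem gives
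\[
\sup_{x_1}\|(e^{-it\Lambda'}h)(x+tv_B)\|_{L^2_{t,x_2,x_3}}\lesssim\|d^{-1/2}\widehat h\|_{L^2}.
\]
Hence $\|\omega_B^{-1}e^{-it\Lambda'}h\|_{L^2L^2}\lesssim(T/R)^{1/2}\|d^{-1/2}\widehat h\|_{L^2}$. Also $\omega_B^4|V_B|\lesssim\lambda^C(R/T)^{3/2}c_B$ by \eqref{majorant} and \eqref{disp}. The product of these two bounds is \eqref{claim}.

\smallskip
$\bullet$\quad\textit{The location of $\phi'$.}
Let $\vartheta=R'/T$. By \eqref{square}, it remains to show that
\be\label{tubebilinear}
\|\omega_B^2V_BV'\|_{L^2L^2}\lesssim\lambda^C(R/T)\,c_B\,\vartheta^{-1/2}\|\phi'\|_{L^2}.
\ee
If $\vartheta\leq\rho$, this follows from \eqref{claim}. Otherwise $R'>1$, and we put $q=p'\,\psi((\nabla\Lambda'-v_B)/\vartheta)$. The contribution of $(p'-q)(D)\phi'$ is again covered by \eqref{claim}. Write $\phi'=\sum_jx_j\phi_j'$ with $\phi_j'=x_j|x|^{-2}\phi'$, so that $\|\phi'_j\|_{L^2}\lesssim(T\vartheta)^{-1}\|\phi'\|_{L^2}$. By \eqref{comm},
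\[
e^{-it\Lambda'}q(D)\phi'=\sum_j\Big[(x_j-tv_{B,j})e^{-it\Lambda'}q(D)\phi_j'-e^{-it\Lambda'}\big(i\p_jq+t(\p_j\Lambda'-v_{B,j})q\big)(D)\phi_j'\Big].
\]
We have $|x-tv_B|\leq T\rho\,\omega_B$ and $|\nabla q|\lesssim\vartheta^{-1}\leq T\rho$. On the support of $q$ we also have $|\nabla\Lambda'-v_B|\leq2\vartheta$. Applying \eqref{claim} to each term, we bound this contribution by
\[
\lambda^C(R/T)\,c_B\,(T\rho^{1/2}+T\vartheta^{1/2})(T\vartheta)^{-1}\|\phi'\|_{L^2}.
\]
As $\rho<\vartheta$, this proves \eqref{tubebilinear}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The system is symmetric hyperbolic, see \eqref{firstorder}. By \cite[Theorems II and III]{Ka}, small $H^N$ data generate a unique solution in $C_tH^N$, which can be continued as long as its $H^N$ norm stays small. The left hand sides of \eqref{boot1} and \eqref{boot2} are continuous in $T_*$, by \eqref{trivialZ}, and both bounds hold for small $T_*$.

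Propositions \ref{energy}, \ref{decay} and \ref{Zest} improve these two bounds to $O(\epsilon)$ and $O(\epsilon^2)$ respectively. For small $\epsilon_0$, the solution is therefore global and satisfies \eqref{final}. Proposition \ref{decay} also gives $\|\p_tf\|_{L^1(I_T;L^2)}\lesssim\epsilon^2T^{-1/4}$. So $f(t)$ has a limit in $L^2$, and \eqref{scatter} follows. \qed

\section{Energy estimate and the integrated decay estimate}\label{secenergy}

\begin{proposition}\label{energy}
Under the assumption \eqref{boot1}, for $0\leq t\leq T_*$,
\be\label{HN}
\|\bu(t)\|_{H^N}+\|f(t)\|_{H^N}\lesssim\epsilon,\qquad\|\p_tf(t)\|_{H^{N-1}}\lesssim\epsilon^2 .
\ee
Moreover, there is a dyadic constant $C_0\geq2$ such that, if $t\geq1$ and $R\geq C_0t$,
\be\label{exterior}
\|P_\lambda f(t)\|_{L^2(|x|\geq R/2)}\lesssim\epsilon\lambda^{-N_3}R^{-1/2-\alpha}.
\ee
\end{proposition}

\begin{proof}
Let $m=\operatorname{diag}(m_a)$, and introduce the symmetric $n\times n$ matrices
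\[
g^{00}=I-G^{00},\qquad g^{0j}=\operatorname{diag}(w_a^j)-G^{0j},\qquad g^{jk}=\operatorname{diag}(A_a^{jk})+G^{jk}.
\]
With $y_\mu=\p_\mu u$ and summation over repeated indices, \eqref{system} reads
\be\label{firstorder}
\begin{gathered}
m^2\p_tu-m^2y_0=0,\qquad g^{kj}\p_ty_j-g^{kj}\p_jy_0=0,\\
g^{00}\p_ty_0+2g^{0j}\p_jy_0-g^{jk}\p_jy_k+m^2u=F .
\end{gathered}
\ee
This has the form $\mathcal A^\mu(\bu)\p_\mu\bu+\mathcal A\bu=O(|\bu|^2)$. The matrices $\mathcal A^\mu$ are symmetric, $\mathcal A^0$ is positive, and $\mathcal A$ is constant and antisymmetric. The usual commutator and Moser estimates show that the energy
\[
E_N=\sum_{|\gamma|\leq N}\int\mathcal A^0\p_x^\gamma\bu\cdot\p_x^\gamma\bu\,dx
\]
satisfies $E_N'\lesssim\|\bu\|_{W^{1,\infty}}E_N$. Gronwall's inequality and $\|\cN\|_{H^{N-1}}\lesssim\|\bu\|_{H^N}^2$ give \eqref{HN}.

Next, $\p_\mu(\mathcal A^\mu\bu\cdot\bu)=O(\|\bu\|_{W^{1,\infty}}|\bu|^2)$. We integrate this over $\{(s,x):0\leq s\leq t,\ |x|\geq(R+C_0s)/8\}$. For large $C_0$ the lateral flux has a favorable sign, so Gronwall's inequality gives
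\[
\|\bu(t)\|_{L^2(|x|\geq R/4)}\lesssim\epsilon R^{-\beta}.
\]
The function $P_\lambda f(t)$ is obtained from $\bu(t)$ by a convolution that is bounded on $L^2$. By nonstationary phase, its kernel is $O(\lambda^3|x|^{-4})$ for $|x|\geq R/4$. The left hand side of \eqref{exterior} is thus $O(\epsilon\lambda^3R^{-\beta})$. It is also $O(\epsilon\lambda^{-N})$. The geometric mean of these bounds, with weights $1-\alpha$ and $\alpha$, gives \eqref{exterior}.
\end{proof}

\subsection{An atomic decomposition of the solution}

A wave of type $(R,\lambda)$ is called \emph{normalized} if its datum satisfies $\|\phi\|_{L^2}\leq R^{-1/2}$. It is an \emph{atom} if it is normalized and one of the following holds:
\be\label{atom}
\|\phi\|_{L^2}\leq\lambda^{-N_1}R^{-1/2}\quad\text{(first kind)},\qquad\quad\|\widehat\phi\|_{L^\infty}\leq R^{3/4}\quad\text{(second kind)}.
\ee
The next lemma writes the solution as a sum of slowly modulated atoms, in the spirit of the restriction norm method \cite{Bo1}. It takes the place of a normal form transformation.

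\begin{lemma}\label{decomp}
Assume \eqref{boot1} and \eqref{boot2}, and let $T\leq T_*$. On $I_T$, each component of $(\bu,\nabla\bu)$ equals $Y+E$, where
\be\label{Ebound}
\|E\|_{L^\infty(I_T;L^2)}+\|E\|_{L^2(I_T;L^\infty)}\lesssim\epsilon T^{-3/5}
\ee
and $Y=\sum_\nu c_\nu e^{i\tau_\nu t}V_\nu$ is a finite sum. Here $|\tau_\nu|\leq T^{-1/4}$, each $V_\nu$ is an atom of type $(R_\nu,\lambda_\nu)$ with $\lambda_\nu\leq T^\delta$, and for all $R,\lambda$,
\be\label{coeff}
\sum_{\nu:\,(R_\nu,\lambda_\nu)=(R,\lambda)}|c_\nu|\lesssim\epsilon\lambda^{1-N_2}(\log2R)^{-8}.
\ee
\end{lemma}

\begin{proof}
We expand the indicator function of $[T,t]$ in a sine series on $[T,2T]$. For $t\in I_T$ this gives
\be\label{series}
f(t)=f(T)+\sum_{l\geq1}\frac{2}{\pi l}\Big(1-\cos\frac{\pi l(t-T)}T\Big)b_l,\qquad b_l=\int_{I_T}\sin\frac{\pi l(s-T)}T\,\p_sf(s)\,ds .
\ee
Let $l_0=T^{3/4}/\pi$. Since $b_l$ is a combination of $\cJ_T(\pm\pi l/T)$, \eqref{boot2} gives
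\be\label{lowmod}
\sum_{l\leq l_0}l^{-1}\|b_l\|_{Z_T}\lesssim\epsilon(\log T)^{-9}.
\ee
We have $N_3\leq(N-1)/50$. Interpolation between \eqref{boot2} and \eqref{HN} therefore gives $\|\p_tf\|_{L^2(I_T;H^{N_3})}\lesssim\epsilon T^{-29/40}$. By the Cauchy--Schwarz and Bessel inequalities,
\be\label{highmod}
\sum_{l>l_0}l^{-1}\|b_l\|_{H^{N_3}}\lesssim l_0^{-1/2}T^{1/2}\epsilon T^{-29/40}\lesssim\epsilon T^{-3/5}.
\ee
These bounds also hold on each earlier dyadic interval. With \eqref{trivialZ}, they imply
\be\label{increment}
\|f(2S)-f(S)\|_{Z_S}\lesssim\epsilon(\log S)^{-9}\qquad\text{for dyadic }2\leq S<T .
\ee

We claim that
\be\label{atT}
\lambda^{N_2}|\varphi_R^TP_\lambda f(T)|_{R,\lambda}\lesssim\epsilon(\log2R)^{-8},\qquad R\leq T .
\ee
For $R<2C_0$ this follows from \eqref{HN}. For $R\geq2C_0$, write
\[
f(T)=f(R/C_0)+\sum_{R/C_0\leq S<T}\big(f(2S)-f(S)\big).
\]
The first term contributes $O(\epsilon R^{-\alpha})$ by \eqref{exterior} and \eqref{trivialZ}. If $S>R$, then $\varphi_R^T=\varphi_R^S$. If $R/C_0\leq S\leq R$, then $\varphi_R^T=\varphi_R^T(\varphi^S_{S/2}+\varphi_S^S)$ and $R\sim S$. In either case, the term indexed by $S$ contributes $O(\epsilon(\log S)^{-9})$ by \eqref{increment}. Summation over dyadic $S$ proves \eqref{atT}.

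Let $g$ be $f(T)$ or one of the $b_l$ with $l\leq l_0$. For $\lambda\leq T^\delta$, write
\[
P_\lambda g=\tilde\varphi_\lambda(D)\sum_{R\leq T}\tilde\varphi_R^T\cdot\varphi_R^TP_\lambda g ,
\]
and split each $\varphi_R^TP_\lambda g$ almost optimally as in \eqref{Znorm}. After multiplication by $\tilde\varphi_R^T$, the two parts are multiples of data of atoms of the first and second kind. To pass from $f$ to $(\bu,\nabla\bu)$ we apply $e^{-it\Lambda}$ and multipliers of order at most one, which costs a factor $\lambda$. These terms of \eqref{series} form $Y$, and \eqref{coeff} follows from \eqref{lowmod} and \eqref{atT}.

What is left in \eqref{series} has the form $\sum_\tau e^{i\tau t}g_\tau$ with $\sum_\tau\|g_\tau\|_{H^{N_3}}\lesssim\epsilon T^{-3/5}$. For the terms with $l>l_0$, this is \eqref{highmod}. For the frequencies $\lambda>T^\delta$, it follows from $\|g\|_{H^{N-1}}\lesssim\epsilon T$ and $\delta(N-1-N_3)\geq3$. We obtain \eqref{Ebound} by applying \eqref{str} to each dyadic piece of each $g_\tau$.
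\end{proof}

\subsection{The integrated decay estimate}

\begin{proposition}\label{decay}
Under the assumptions \eqref{boot1} and \eqref{boot2},
\[
\int_0^{T_*}\|\bu(t)\|_{W^{1,\infty}}\,dt\lesssim\epsilon,\qquad\|\p_tf\|_{L^2(I_T;L^2)}\lesssim\epsilon^2T^{-3/4}.
\]
\end{proposition}

\begin{proof}
By \eqref{linear}, a normalized wave satisfies
\[
\|V\|_{L^2L^\infty}\lesssim\lambda^{C_*}T^{-1/2}\min\{1,RT^{-1/2}\},\qquad\|V\|_{L^4L^4}^2\leq\|V\|_{L^2L^\infty}\|V\|_{L^\infty L^2}\lesssim\lambda^{C_*}T^{-3/4}.
\]
Summing with the help of \eqref{coeff}, we find
\be\label{Ybound}
\|Y\|_{L^2L^\infty}\lesssim\epsilon T^{-1/2}(\log T)^{-7},\qquad\|Y\|_{L^4L^4}\lesssim\epsilon T^{-3/8}.
\ee
By \eqref{Ebound}, the same bounds hold for $(\bu,\nabla\bu)$ on $I_T$. The first gives $\int_{I_T}\|\bu\|_{W^{1,\infty}}dt\lesssim\epsilon(\log T)^{-7}$, which is summable over dyadic $T$. The times $t\leq2$ are covered by \eqref{HN}. The second gives the bound on $\p_tf$, since $|\cN|\lesssim|\bu|^2+|\nabla\bu|^2$.
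\end{proof}

\section{The $Z$-norm estimate}\label{secZ}

\begin{proposition}\label{Zest}
Under the assumptions \eqref{boot1} and \eqref{boot2}, for $|\tau|\leq T^{-1/4}$,
\[
\|\cJ_T(\tau)\|_{Z_T}\lesssim\epsilon^2(\log T)^{-10}.
\]
\end{proposition}

For bounded $T$ this follows from \eqref{HN} and \eqref{trivialZ}, so $T$ is large throughout the section. We reduce the proposition to an estimate for free waves.

Fix $\chi\in C_c^\infty((1/2,4))$ with $\chi=1$ on $[1,2]$. Let $V_i=e^{-it\Lambda_i}p_i(D)\phi_i$, $i=1,2$, be normalized waves of types $(R_i,\lambda_i)$, with
\[
\lambda_2\leq\lambda_1=:\lambda\leq T^{0.001},\qquad R_-:=\min\{R_1,R_2\},\qquad R_+:=\max\{R_1,R_2\}.
\]
For $|\tau|\leq5T^{-1/4}$ and an output frequency $\lambda_3$, define
\be\label{defB}
\cB=\int_\R\chi(t/T)e^{i\tau t}e^{it\Lambda_3}P_{\lambda_3}(V_1V_2)\,dt,\qquad[\cB]=\sup_{R_3\leq T}R_3^{1/2}\|\varphi_{R_3}^T\cB\|_{L^2}.
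\ee
Note that $\cB=0$ unless $\lambda_3\lesssim\lambda$. This notation is kept for the rest of the section.

\begin{proposition}\label{atoms}
If $V_1$ and $V_2$ are atoms and $\lambda\leq T^\delta$, then for all $R_3\leq T$,
\be\label{atomest}
|\varphi_{R_3}^T\cB|_{R_3,\lambda_3}\lesssim\lambda_1^{-2}\lambda_2^{N_2-2}\cdot\begin{cases}T^{-\kappa/4}&\text{if }R_-\leq T^\kappa,\\1&\text{if }R_->T^\kappa.\end{cases}
\ee
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Zest}, assuming Proposition \ref{atoms}]
We must estimate $\lambda_3^{N_2}|\varphi^T_{R_3}P_{\lambda_3}\cJ_T(\tau)|_{R_3,\lambda_3}$. If $\lambda_3>T^\delta$, it is $O(\epsilon^2T^{-1})$ by \eqref{HN} and \eqref{trivialZ}. Let $\lambda_3\leq T^\delta$. By \eqref{trivialZ}, we may then discard any part of $\cJ_T(\tau)$ that is $O(\epsilon^2T^{-3/5})$ in $L^2$.

Expand $\cN$ to second order and insert Lemma \ref{decomp}. We estimate in $L^1(I_T;L^2)$, using \eqref{HN}, \eqref{Ebound} and \eqref{Ybound}. The cubic remainder is $O(\epsilon^3T^{-1})$, and the quadratic terms that contain a factor $E$ are $O(\epsilon^2T^{-3/5})$. We are left with finitely many terms
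\[
\int\mathbf 1_{I_T}(t)\chi(t/T)e^{i\tau t}e^{it\Lambda_3}P_{\lambda_3}(YY')\,dt .
\]
Define $\iota(t)$ by $\widehat\iota(\sigma)=\psi(T^{1/4}\sigma)\widehat{\mathbf 1_{I_T}}(\sigma)$. Since $|\widehat{\mathbf 1_{I_T}}(\sigma)|\lesssim\min\{T,|\sigma|^{-1}\}$,
\[
\|\mathbf 1_{I_T}-\iota\|_{L^2}\lesssim T^{1/8},\qquad\|\widehat\iota\|_{L^1}\lesssim\log T .
\]
By \eqref{Ybound}, replacing $\mathbf 1_{I_T}$ with $\iota$ causes an error $O(\epsilon^2T^{-5/8})$ in $L^2$. After Fourier inversion for $\iota$, we have a superposition of expressions \eqref{defB}, with total modulation at most $5T^{-1/4}$. By \eqref{coeff} and \eqref{atomest}, its contribution is bounded by a constant times
\[
\epsilon^2\log T\sum_{\lambda_1,\lambda_2}\frac1{\lambda_1\lambda_2}\Big[T^{-\kappa/4}+\Big(\sum_{R>T^\kappa}(\log2R)^{-8}\Big)^2\Big]\lesssim\epsilon^2(\log T)^{-13}.\qedhere
\]
\end{proof}

\subsection{Estimates valid for all interactions}

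\begin{lemma}\label{rough}
We have
\be\label{roughest}
[\cB]\lesssim\lambda^C(R_-/R_+)^{1/2},\qquad[\cB]\lesssim\lambda^CT^{3/4}(R_1R_2)^{-1/2},\qquad\|\widehat\cB\|_{L^\infty}\lesssim T(R_1R_2)^{-1/2}.
\ee
\end{lemma}

\begin{proof}
Let $\|g\|_{L^2}=1$. Then $V_3=e^{-it\Lambda_3}P_{\lambda_3}(\varphi^T_{R_3}g)$ is a wave of type $(R_3,\lambda_3)$. By \eqref{bilinear},
\[
|\langle\varphi^T_{R_3}\cB,g\rangle|\lesssim T^{1/2}\|V_2\|_{L^\infty L^2}\|V_1V_3\|_{L^2L^2}\lesssim\lambda^C(R_1/R_2)^{1/2}R_3^{-1/2}.
\]
The indices $1$ and $2$ may be exchanged, so the first bound holds. The second follows from $\|\cB\|_{L^2}\lesssim\|V_1\|_{L^2L^4}\|V_2\|_{L^2L^4}$ and \eqref{str}. The third follows from $\|V_1V_2\|_{L^1_x}\lesssim(R_1R_2)^{-1/2}$.
\end{proof}

With $\Phi(\zeta,\eta)=\Lambda_3(\zeta+\eta)-\Lambda_1(\zeta)-\Lambda_2(\eta)$, we have, up to a constant factor,
\be\label{Bhat}
\widehat\cB(\xi)=T\varphi_{\lambda_3}(\xi)\int\widehat\chi\big(-T(\tau+\Phi(\xi-\eta,\eta))\big)(p_1\widehat{\phi_1})(\xi-\eta)(p_2\widehat{\phi_2})(\eta)\,d\eta .
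\ee
For $\rho$-cubes $B_i$ that meet $\cD_{\lambda_i}$, let $\cB_{B_1,B_2}$ be the expression \eqref{defB} with $V_i$ replaced by $\theta_{B_i}(D)V_i$. Let $z_1,z_2$ be the centers of the cubes. Put $z_3=z_1+z_2$ and $v_i=\nabla\Lambda_i(z_i)$ for $i=1,2,3$. With a large constant $C_1$, we call the pair $(B_1,B_2)$ \emph{resonant} if
\be\label{resonant}
|v_1-v_2|\leq C_1\rho\qquad\text{and}\qquad|\Phi(z_1,z_2)|\leq C_1(\rho+T^{-1/4}).
\ee
A function is \emph{negligible} if its $L^2$ norm is $O_j(T^{-j})$ for every $j$. In our applications there are $O(T^{10})$ pairs of cubes, so sums of negligible pieces are negligible.

\begin{lemma}\label{local}
Suppose that $R_+<T$ and $\max\{R_+/T,T^{-0.49}\}\leq\rho\leq1$. If $(B_1,B_2)$ is not resonant, then $\cB_{B_1,B_2}$ is negligible. For every pair, $\cB_{B_1,B_2}$ is negligible outside the set
\[
\{x:\ |x-t(v_1-v_3)|\leq C_1T\rho\ \text{ for some }t\in J\}.
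\]
\end{lemma}

\begin{proof}
Let $\theta$ be a bump function adapted to a cube of side $O(\rho)$ and center $z$, and let $v=\nabla\Lambda(z)$. For $|t|\leq4T$, the kernel of $e^{-it\Lambda}\theta(D)$ is
\be\label{kernel}
O_j\big((\rho|x-tv|)^{-j}\big)\qquad\text{where }|x-tv|\gg T\rho .
\ee
Indeed, after the substitution $\xi=z+\rho\xi'$, the gradient of the phase has size $\rho|x-tv|$, while its higher derivatives are $O(T\rho^2)$. So we can integrate by parts repeatedly.

We have $T\rho^2\geq T^{0.02}$ and $R_i\leq T\rho$. Hence $\theta_{B_i}(D)V_i(t)$, which is bounded in $L^2\cap L^\infty$, is negligible outside a ball $|x-tv_i|\lesssim T\rho$. If the first condition in \eqref{resonant} fails, the two balls are disjoint. If the second fails, then $|\tau+\Phi|\geq T^{-1/4}$ on $B_1\times B_2$, and we use the decay of $\widehat\chi$ in \eqref{Bhat}. This proves the first assertion.

The product of the two localized waves is negligible outside $|x-tv_1|\lesssim T\rho$ and has Fourier support in $B_1+B_2$. The second assertion follows by applying \eqref{kernel} to $e^{it\Lambda_3}P_{\lambda_3}$, localized to that cube.
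\end{proof}

We also need to express a frequency in terms of its velocity. To $\Lambda=\Lambda_{a,\pm}$ we associate the symmetric $4\times4$ matrices $M$ and $Q=M^{-1}$, where
\[
Mk\cdot k=m_a^{-2}\big(k_0^2+2k_0\,w_a\cdot k'-A_ak'\cdot k'\big),\qquad k=(k_0,k')\in\R\times\R^3 .
\]
Both have signature $(+,-,-,-)$. The vector $k=(\Lambda(\xi),-\xi)$ satisfies $Mk\cdot k=1$. Differentiation in $\xi$ shows that $Mk$ is parallel to $X=(1,\nabla\Lambda(\xi))$. Its first component is $1/s$, where $s=\pm m_a^2/\Omega_a(\xi)$. Therefore
\be\label{shell}
k=s^{-1}QX,\qquad k\cdot X=s,\qquad QX\cdot X=s^2,\qquad|s|\sim\langle\xi\rangle^{-1}.
\ee
We write $M_i,Q_i,k_i,X_i,s_i$ for these objects when $\Lambda=\Lambda_i$ and $\xi=z_i$. Then
\be\label{momentum}
k_3-k_1-k_2=(\Phi(z_1,z_2),0,0,0).
\ee

\subsection{Interactions with a well localized input}

We use two classical facts.

\begin{enumerate}
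\item[(A)] Let $\cP\neq0$ be a polynomial on $\R^3$ of degree at most $8$, and let $\|\cP\|$ be the largest modulus of its coefficients. In any fixed ball, the set $\{|\cP|\leq\sigma\|\cP\|\}$ has measure $O(\sigma^{1/8})$. See \cite{CW}.
\item[(B)] Let $g_1,g_2$ be continuous semi-algebraic functions on a locally closed semi-algebraic set, and suppose that $g_2$ vanishes wherever $g_1$ does. Then $g_2^{r_0}=hg_1$ for some integer $r_0\geq1$ and some continuous function $h$. This is the \L ojasiewicz inequality, see \cite[Section 2.6]{BCR}.
\end{enumerate}

\begin{lemma}\label{thin}
There is an absolute constant $\kappa\in(0,10^{-3}]$ such that $[\cB]\lesssim\lambda^CT^{-\kappa/2}$ whenever $R_-\leq T^\kappa$.
\end{lemma}

\begin{proof}
For $X\in\R^4$ and $i,j\in\{1,2\}$, let $q_i=Q_iX\cdot X$ and $d_{ij}=M_3Q_iX\cdot Q_jX$. Define the homogeneous polynomial
\[
\cP(X)=(q_2d_{11}+q_1d_{22}-q_1q_2)^2-4q_1q_2d_{12}^2 .
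\]

We first show that if $\cP\equiv0$, then $M_3Q_1$ and $M_3Q_2$ are scalar matrices. The forms $q_i$ have rank four, so they are irreducible. Hence $q_1$ divides $q_2d_{11}$, and $q_2$ divides $q_1d_{22}$. Suppose that $q_1$ and $q_2$ are not proportional. Then each $d_{ii}$ is a multiple of $q_i$. This says that both $M_3Q_i$ are scalar, which makes $Q_1$ and $Q_2$ proportional, a contradiction. So $Q_2=c^2Q_1$ for some $c>0$, in view of the signatures. In that case
\[
\cP=c^4q_1^2\big((1+c)^2d_{11}-q_1\big)\big((1-c)^2d_{11}-q_1\big).
\]
One of the last two factors vanishes identically. Thus $M_3Q_1$ is scalar, and so is $M_3Q_2$.

Apply (B) on the open set of all triples of symmetric matrices of signature $(+,-,-,-)$. The matrices allowed by \eqref{param} lie in a compact subset. We obtain an absolute integer $r_0$ such that
\be\label{loj}
\operatorname{dist}(M_3Q_1,\R I)+\operatorname{dist}(M_3Q_2,\R I)\lesssim\|\cP\|^{1/r_0}.
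\ee
Let $\kappa=\min\{10^{-3},1/(64r_0)\}$. By the first bound in \eqref{roughest}, we may assume $R_+\leq T^{2\kappa}$, so that $R_1R_2\leq T^{3\kappa}$. By \eqref{linear},
\be\label{V2}
\|V_2\|_{L^1L^\infty}\lesssim\lambda^CT^{-1/2}R_2 .
\ee
We use Lemma \ref{local} with $\rho=T^{-1/4}$. For a resonant pair, \eqref{shell} and \eqref{momentum} give
\be\label{k3}
k_3=s_1^{-1}Q_1X_1+s_2^{-1}Q_2X_1+O(\lambda\rho),\qquad s_1^2=q_1(X_1),\qquad s_2^2=q_2(X_1)+O(\rho).
\ee

\smallskip
$\bullet$\quad\textit{The case $\|\cP\|\leq T^{-1/8}$.}
Apply $s_3M_3$ to the first identity in \eqref{k3}. By \eqref{loj}, $X_3$ differs from a multiple of $X_1$ by $O(\lambda T^{-1/(8r_0)})$. Both vectors have first component one, so $|v_3-v_1|\lesssim\lambda T^{-8\kappa}$. By Lemma \ref{local}, $\varphi_{R_3}^T\cB$ is negligible unless $R_3\lesssim\lambda T^{1-8\kappa}$. For such $R_3$, \eqref{V2} gives
\[
R_3^{1/2}\|\cB\|_{L^2}\lesssim\lambda^CT^{-4\kappa}R_2\leq\lambda^CT^{-\kappa}.
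\]

$\bullet$\quad\textit{The case $\|\cP\|>T^{-1/8}$.}
Insert \eqref{k3} into $M_3k_3\cdot k_3=1$ and multiply by $s_1^2s_2^2$. At $X=X_1$ we obtain
\[
q_2d_{11}+q_1d_{22}-q_1q_2=-2s_1s_2d_{12}+O(\lambda^2\rho).
\]
Squaring gives $\cP(1,v_1)=O(\lambda^2\rho)$. Let $\mathcal E$ be the union of the cubes $B_1$ that belong to some resonant pair. On $\mathcal E$ we have $|\cP(1,\nabla\Lambda_1)|\lesssim\lambda^2T^{-1/8}\|\cP\|$. By (A) and \eqref{inj},
\[
|\mathcal E|\lesssim\lambda^CT^{-1/64}.
\]
Up to a negligible error, we may replace $V_1$ by the sum of $\theta_{B_1}(D)V_1$ over these cubes. Since $\|\widehat{\phi_1}\|_{L^\infty}\lesssim\|\phi_1\|_{L^1}\lesssim R_1$, this sum has $L^2$ norm $O(R_1|\mathcal E|^{1/2})$. By \eqref{V2},
\[
[\cB]\lesssim\lambda^CR_1R_2T^{-1/128}\leq\lambda^CT^{-\kappa}.\qedhere
\]
\end{proof}

\subsection{The High $\times$ Low type interaction}

\begin{lemma}\label{highlow}
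Let $C_2$ be a large constant. Suppose that $\lambda_1\geq C_2\lambda_2^3$ and $R_+\leq T^{0.8}$, and put $\bar R=\max\{R_+,T^{0.52}\}$. Then $\varphi_{R_3}^T\cB$ is negligible unless $R_3\gtrsim T\lambda^{-2}$. Moreover,
\be\label{HLest}
\|\cB\|_{L^2}\lesssim\lambda^CT^{0.001}\Big(1+\frac{\bar R^{3/2}}T\Big)\min\Big\{\|\phi_1\|_{L^2},\Big(\frac{\bar R}T\Big)^{3/2}\|\widehat{\phi_1}\|_{L^\infty}\Big\}\|\phi_2\|_{L^2}+T^{-10}.
\ee
\end{lemma}

\begin{proof}
We use Lemma \ref{local} with $\rho=\bar R/T\in[T^{-0.48},T^{-0.2}]$. Only resonant pairs need to be considered.

\smallskip
$\bullet$\quad\textit{The output separates from the inputs.}
Take the scalar product of \eqref{momentum} with $X_1$ and use \eqref{shell}. This gives
\[
\Phi(z_1,z_2)=s_3-s_1-s_2+O(\lambda|v_3-v_1|+\lambda\rho).
\]
Here $|s_1|+|s_3|\lesssim\lambda^{-1}$ and $|s_2|\gtrsim\lambda_2^{-1}$. So $|s_3-s_1-s_2|\gtrsim\lambda^{-1}$ if $C_2$ is large. By \eqref{resonant} and $\lambda\leq T^{0.001}$,
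\be\label{transversal}
|v_3-v_1|\gtrsim\lambda^{-2}.
\ee
The first assertion now follows from Lemma \ref{local}.

\smallskip
$\bullet$\quad\textit{Reduction to one pair of cubes.}
Let $|\xi|\sim\lambda$. On the ball $|\eta|\leq10\lambda_2$, the Hessian of $\Lambda_2(\eta)$ dominates that of $\Lambda_1(\xi-\eta)$, by \eqref{convex} and $\lambda\geq C_2\lambda_2^3$. So for one choice of sign,
\be\label{definite}
\pm\nabla_\eta^2\big[\Phi(\xi-\eta,\eta)\big]\gtrsim\lambda^{-1}I\qquad\text{on this ball}.
\ee
If $\xi\in B_1+B_2$ for a resonant pair, the $\eta$-gradient of $\Phi(\xi-\eta,\eta)$ at $z_2$ is $O(\rho)$. By \eqref{definite}, all such $z_2$ lie in one ball of radius $O(\lambda\rho)$. Hence the Fourier supports of the resonant pieces overlap $O(\lambda^3)$ times. By \eqref{inj}, each $B_2$ belongs to $O(\lambda^9)$ resonant pairs.

Let $\Psi=|\widehat{\phi_1}|+\bar R^{-1}|\nabla\widehat{\phi_1}|$, and let $B_1^*$ be the concentric double of $B_1$. As $\phi_1$ is supported in $|x|\leq4\bar R$, we have $\|\Psi\|_{L^2}\lesssim\|\phi_1\|_{L^2}$ and, by Bernstein's inequality, $\|\Psi\|_{L^\infty}\lesssim\|\widehat{\phi_1}\|_{L^\infty}$. Thus $\|\Psi\|_{L^2(B_1^*)}$ is controlled by the minimum in \eqref{HLest}. It suffices to prove that, up to a negligible error,
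\be\label{onepair}
\|\cB_{B_1,B_2}\|_{L^2}\lesssim\lambda^CT^{0.001}(1+\rho^2\bar R)^{1/2}\|\Psi\|_{L^2(B_1^*)}\|\widehat{\phi_2}\|_{L^2(B_2)}.
\ee

$\bullet$\quad\textit{Localization to thin slabs.}
Let $\sigma=T^{-0.999}\leq\rho^2$. In \eqref{Bhat} we may restrict the integration to
\[
\Sigma=\{(\zeta,\eta)\in B_1\times B_2:\ |\tau+\Phi(\zeta,\eta)|\leq\sigma\}.
\]
Let $e=(v_3-v_1)/|v_3-v_1|$. By \eqref{resonant} and \eqref{transversal}, on $B_1\times B_2$ we have
\be\label{taylor}
\Phi(\zeta,\eta)=\Phi(z_1,z_2)+(v_3-v_1)\cdot(\zeta+\eta-z_3)+O(\rho^2),\qquad e\cdot\nabla_\zeta\Phi\gtrsim\lambda^{-2}.
\ee
So on $\Sigma$, the quantity $e\cdot(\zeta+\eta)$ lies within $O(\lambda^2\rho^2)$ of a fixed number $c$. Put $\ell=\lambda^2\rho^2+\bar R^{-1}$ and, for $j\in\Z$,
\[
S_j=\{\eta\in B_2:\ j\ell\leq e\cdot\eta<(j+1)\ell\},\qquad S_j'=\{\zeta\in B_1^*:\ |e\cdot\zeta+j\ell-c|\leq C'\ell\}.
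\]
Since $\bar R^{-1}\leq\rho$, we can choose the constant $C'$ so that $S_j'$ contains the ball of radius $\bar R^{-1}$ around $\zeta$ whenever $(\zeta,\eta)\in\Sigma$ and $\eta\in S_j$. The sets $S_j'$ have bounded overlap. Up to a negligible error, $|\widehat{\cB_{B_1,B_2}}|\lesssim\sum_jg_j$, where
\[
g_j(\xi)=T\int_{S_j}\mathbf 1_\Sigma(\xi-\eta,\eta)\,|\widehat{\phi_1}(\xi-\eta)\widehat{\phi_2}(\eta)|\,d\eta .
\]

Fix $\xi\in B_1+B_2$ and a section of $B_2$ by a plane orthogonal to $e$. Use polar coordinates centered at the minimum point of $\pm\Phi(\xi-\eta,\eta)$ on this convex set. By \eqref{definite}, the radial derivative at radius $r$ is $\gtrsim r/\lambda$. So the subset where $|\tau+\Phi|\leq\sigma$ has area $O(\lambda\sigma)$, and
\be\label{slice1}
\int_{S_j}\mathbf 1_\Sigma(\xi-\eta,\eta)\,d\eta\lesssim\lambda\sigma\ell .
\ee
Now fix $\eta\in S_j$. By \eqref{taylor}, each line parallel to $e$ meets $\{\zeta:(\zeta,\eta)\in\Sigma\}$ in a set of length $O(\lambda^2\sigma)$. The one-dimensional Sobolev inequality gives $|\widehat{\phi_1}(\zeta)|^2\lesssim\bar R\int_{|r|\leq1/\bar R}\Psi^2(\zeta+re)\,dr$. Hence
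\be\label{slice2}
\int\mathbf 1_\Sigma(\zeta,\eta)|\widehat{\phi_1}(\zeta)|^2\,d\zeta\lesssim\lambda^2\sigma\bar R\,\|\Psi\|_{L^2(S_j')}^2 .
\ee
By the Cauchy--Schwarz inequality in $\eta$, \eqref{slice1} and \eqref{slice2},
\[
\|g_j\|_{L^2}\lesssim\lambda^{3/2}T\sigma(\ell\bar R)^{1/2}\|\Psi\|_{L^2(S'_j)}\|\widehat{\phi_2}\|_{L^2(S_j)}.
\]
The Cauchy--Schwarz inequality in $j$ now gives \eqref{onepair}.
\end{proof}

\subsection{Proof of Proposition \ref{atoms}}

By \eqref{trivialZ}, the left hand side of \eqref{atomest} is $O(\lambda^{N_1}[\cB])$. Also $\lambda^{N_1+C_*}=\lambda^{2N_1-2}\leq\lambda^{-2}T^{\kappa/4}$. So \eqref{atomest} holds whenever
\be\label{gain}
[\cB]\lesssim\lambda^{C_*}T^{-\kappa/2}.
\ee
Lemma \ref{thin} gives \eqref{gain} if $R_-\leq T^\kappa$, and Lemma \ref{rough} gives it if $R_-\leq T^{-\kappa}R_+$. We therefore assume $R_->T^\kappa$ and $R_->T^{-\kappa}R_+\geq T^{-0.001}R_+$.

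If $\lambda<C_2\lambda_2^3$, the first bound in \eqref{roughest} suffices, because
\[
\lambda^{2N_1-2}\lesssim\lambda^{-2}\lambda_2^{6N_1}=\lambda^{-2}\lambda_2^{N_2-2}.
\]
This covers in particular all High $\times$ High interactions. Now let $\lambda\geq C_2\lambda_2^3$, and write $R_+=T^r$.

\smallskip
$\bullet$\quad If $r>0.8$, the second bound in \eqref{roughest} gives \eqref{gain}.

\smallskip
$\bullet$\quad If $0.52\leq r\leq0.8$, we use $[\cB]\leq T^{1/2}\|\cB\|_{L^2}$ and the first entry of the minimum in \eqref{HLest}. We obtain \eqref{gain}, since
\[
[\cB]\lesssim\lambda^{C_*}T^{0.002}\big(T^{1/2-r}+T^{(r-1)/2}\big)\lesssim\lambda^{C_*}T^{-0.018}.
\]

$\bullet$\quad If $r<0.52$, the second entry of the minimum gives
\[
[\cB]\lesssim\lambda^{C_*}T^{-0.218}R_+^{-1/2}\|\widehat{\phi_1}\|_{L^\infty}+T^{-9}.
\]
Since $\|\widehat{\phi_1}\|_{L^\infty}\lesssim R_1$, this implies \eqref{gain} when $r\leq0.4$. It also implies \eqref{gain} when $V_1$ is of the second kind, because $R_+^{1/4}\leq T^{0.13}$.

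\smallskip
$\bullet$\quad There remains the case in which $0.4<r<0.52$ and $V_1$ is of the first kind. Then $\lambda^{N_1}V_1$ is normalized, so \eqref{roughest} gives $[\cB]\lesssim\lambda^{C_*-N_1}=\lambda^{-2}$. By Lemma \ref{highlow} and \eqref{trivialZ}, we may assume $R_3\gtrsim T\lambda^{-2}$. The last bound in \eqref{roughest} then gives
\[
R_3^{-3/4}\|\widehat{\varphi_{R_3}^T\cB}\|_{L^\infty}\lesssim\lambda^{3/2}T^{-0.75}T^{0.601}\leq\lambda^{-2}.
\]
Taking $g'=0$ in \eqref{Znorm}, we obtain \eqref{atomest}. \qed

\section{Sharpness of the weight}\label{secsharp}

We prove Theorem \ref{sharp}. The wave $u_1$ will amplify $u_2$ by parametric resonance, until the third equation can no longer be solved. Let $h>0$ be small. We write $O(h^\infty)$ for a quantity that is $O_j(h^j)$ for every $j$. Since $\beta<1/2$, we can fix $\sigma\in(0,1/2)$ with $(\frac12+\sigma)(\frac32+\beta)<1$. Put
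\[
\ell=h^{-1/2-\sigma},\qquad t_*=2\pi\lceil20h^{-1}\log(1/h)\rceil .
\]

$\bullet$\quad\textit{The choice of data.}
By variation of constants, the map $(y,y')(0)\mapsto(y,y')(2\pi)$ for the Mathieu equation $y''+y=h\cos(2t)y$ is
\[
I+\frac{\pi h}2\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(h^2).
\]
It has a real eigenvalue larger than $e^h$, with an eigenvector $(1,c)$ where $c=1+O(h)$. The corresponding solution $y$ equals $\cos t+\sin t+O(h)$ on $[0,1]$. Hence $y\geq h^{-20}/2$ on $[t_*,t_*+1]$.

Let $g$ be a real Schwartz function with $\int g=1$ and $\widehat g$ supported in the unit ball. At $t=0$ we prescribe
\[
(u_1,\p_tu_1)=(h\psi(x/\ell),0),\qquad(u_2,\p_tu_2)=(1,c)\,hg(h^{1/2}x),\qquad(u_3,\p_tu_3)=(0,0).
\]
The norms in \eqref{data} are $O(h\ell^{3/2+\beta})$, which tends to zero with $h$. Suppose that a global $C^2$ solution exists. Then $u_1$ and $u_2$ are the unique solutions of the first two equations of \eqref{example}, which are linear. We estimate them for $0\leq t\leq t_*+1$.

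\smallskip
$\bullet$\quad\textit{The wave $u_1$.}
We have
\[
u_1(t,x)=\frac h{(2\pi)^3}\int e^{ix\cdot\xi/\ell}\cos\big(t\sqrt{4+|\xi|^2/\ell^2}\big)\widehat\psi(\xi)\,d\xi ,
\]
so $|u_1|\lesssim h$. The $\xi$-derivatives of order $j\geq1$ of the cosine are $O_j((t_*^{1/2}\langle\xi\rangle/\ell)^j)$, and $t_*^{1/2}/\ell\leq h^{\sigma/2}$. Expand the cosine at $\xi=0$ to a high order. The monomials of positive degree produce derivatives of $\psi$ at $x/\ell$, which vanish for $|x|\leq\ell$. Therefore
\be\label{pump}
u_1=h\cos2t+O(h^\infty)\qquad\text{for }|x|\leq\ell .
\ee

$\bullet$\quad\textit{The growth of $u_2$.}
Let $\tilde u$ solve $(\p_t^2-\Delta+1-h\cos2t)\tilde u=0$ with the data of $u_2$. Then
\[
\tilde u(t,x)=\frac h{(2\pi)^3}\int e^{ih^{1/2}x\cdot\xi}\,y(t;h\,\xi\cdot\xi)\,\widehat g(\xi)\,d\xi,\qquad\int\tilde u\,dx=h^{-1/2}y(t),
\]
where $y(t;s)$ solves $y''+(1+s-h\cos2t)y=0$ with data $(1,c)$. This function is entire in $s$. For complex $|s|\leq4h$, Gronwall's inequality bounds it by $O(e^{5ht})$, and hence by a fixed power $h^{-C}$. Cauchy's estimates in $\xi$ and integration by parts give
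\[
|\tilde u|\lesssim_jh^{-C}\langle h^{1/2}x\rangle^{-j}\qquad\text{for every }j .
\]
So $\tilde u$ is $O(h^\infty)$ in $(L^1\cap L^2)(|x|\geq\ell)$. Together with \eqref{pump}, this shows that
\[
(\p_t^2-\Delta+1-u_1)(u_2-\tilde u)=(u_1-h\cos2t)\tilde u=O(h^\infty)\quad\text{in }L^2 .
\]
Since $|u_1|\lesssim h$, the energy estimate up to time $t_*+1$ loses only a fixed power of $h$. Thus $\|u_2-\tilde u\|_{L^2}=O(h^\infty)$, and
\[
\int_{|x|\leq\ell}u_2\,dx\geq h^{-20}\qquad\text{for }t\in[t_*,t_*+1].
\]
The ball $|x|\leq\ell$ is covered by $O(h^{-3})$ unit balls. For one of them, say $B$, we have
\be\label{large}
\int_{t_*}^{t_*+1}\int_Bu_2^2\,dx\,dt\geq h^{-1}.
\ee

$\bullet$\quad\textit{The contradiction.}
We use the test function method, see \cite{MP}. Let $\Theta\geq0$ be a translate of a fixed function in $C_c^\infty(\R^4)$, equal to one on $[t_*,t_*+1]\times B$. We have $|(\p_t^2-\Delta+1)\Theta^4|\lesssim\Theta^2$. The third equation of \eqref{example} therefore gives
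\[
\iint(u_2^2+u_3^2)\Theta^4=\iint u_3\,(\p_t^2-\Delta+1)\Theta^4\leq\iint u_3^2\Theta^4+O(1).
\]
For small $h$, this contradicts \eqref{large}. \qed

\end{document}
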